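# Tight Randomized Bounds for Weighted and Generalized k-Server on Uniform Metrics

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine, up to constant factors, the randomized competitive ratios of the weighted and generalized $k$-server problems on uniform metrics. For weighted $k$-server, earlier work placed the ratio between $\Omega(2^k)$ and $\exp(O(k^2))$. We give an $O(2^k)$-competitive algorithm, which also solves generalized $k$-server with arbitrary weights. For generalized $k$-server with equal weights, earlier work placed the ratio between $\Omega(k)$ and $O(k^2\log k)$. We show that the same algorithm is $O(k\log k)$-competitive, and we prove a matching lower bound. The algorithm nests copies of a selection rule used in private continual release: hold an exponentially weighted sample, redraw it rarely, and accept a small relative error.

## 1 Introduction

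Paging is one of the best understood online problems. It asks us to move $k$ identical servers in a uniform metric so that every requested point is covered. The optimal competitive ratio is $k$ for deterministic algorithms (Sleator and Tarjan, 1985) and $\Theta(\log k)$ for randomized ones (Fiat et al., 1991).

The picture changes once the servers are distinguishable. In the *weighted $k$-server* problem, each server has its own cost per move (Fiat and Ricklin, 1994). In the *generalized $k$-server* problem, each server lives in its own space, and a request names one point in every space, at least one of which must be covered (Koutsoupias and Taylor, 2004). Even on uniform metrics, the deterministic ratio of weighted $k$-server is doubly exponential in $k$ (Bansal et al., 2017).

Randomization helps when the requests are fixed in advance, but the size of the gain has remained open. For weighted $k$-server, Ayyadevara and Chiplunkar (2021) proved a lower bound of $\Omega(2^k)$, and Bijoy et al. (2025) proved an upper bound of $\exp(O(k^2))$. For generalized $k$-server with equal weights, Bienkowski et al. (2019) proved bounds of $\Omega(k)$ and $O(k^2\log k)$.

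We close both gaps with an idea from differential privacy. Li et al. (2026) track an attribute with a nearly minimum cumulative sum in a non-adaptive stream. They show that if a relative error is allowed, the selection needs to change only rarely. In their setting, each change consumes privacy budget. In ours, it moves a heavy server.

### 1.1 Results

**An optimal algorithm for arbitrary weights.** We give an $O(2^k)$-competitive algorithm for generalized $k$-server on weighted uniform metrics (Theorem 3.1). This problem contains weighted $k$-server on uniform metrics, so the randomized ratio of both problems is $\Theta(2^k)$. The hidden constant is independent of the weights and of the number of points.

**Tight bounds for equal weights.** With equal weights, the algorithm is $O(k\log k)$-competitive. We prove that every randomized algorithm has ratio $\Omega(k\log k)$, even when each space has only $k$ points (Theorem 4.2).

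**Balanced partitioning.** A one-level version of the algorithm is $O(n\log n)$-competitive for online bisection of $n$ elements, and more generally for any number of equal clusters (Theorem A.1). We do not claim that this bound is tight.

**Table 1.** Randomized competitive ratios. The earlier bounds are the best known to us, though our knowledge of very recent work on these problems may be incomplete.

| Problem | Earlier bounds | New bound | Source |
|---|---|---|---|
| Weighted $k$-server | $\Omega(2^k)$, $\exp(O(k^2))$ | $\Theta(2^k)$ | Thm. 2.1, 3.1 |
| Generalized, any weights | $\Omega(2^k)$, $\exp(O(k^2))$ | $\Theta(2^k)$ | Thm. 2.1, 3.1 |
| Generalized, equal weights | $\Omega(k)$, $O(k^2\log k)$ | $\Theta(k\log k)$ | Thm. 3.1, 4.2 |
| Online bisection | $\tilde O(n^{23/12})$ | $O(n\log n)$ | Thm. A.1 |

As usual in competitive analysis, we do not restrict running time. Our algorithms are finite but not polynomial-time.

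### 1.2 Technical Overview

The $\mathsf{MinSelect}$ algorithm of Li et al. (2026) samples an attribute with probability exponentially decreasing in its cumulative sum, and holds it until it becomes inaccurate. For a non-adaptive stream, the total exponential weight is a fixed function of time. The number of redraws can therefore be charged to the drop in its logarithm. The rate in the exponent is lowered as the scale of the problem grows.

We view the placement of the heaviest server as such a selection problem. An attribute is a position for that server, together with a strategy for the lighter servers. Its loss on a request is the probability that it leaves the request uncovered. The lighter strategy is built in the same way, with a larger rate.

The relative error guarantee is what makes this recursion efficient. At level $a$ there are effectively $2^{2^{O(a)}}$ candidates. Following them in random order, as in Bijoy et al. (2025), *multiplies* the ratio by the logarithm of this number, and these factors accumulate to $\exp(O(k^2))$. A selection with small relative error multiplies the ratio by a constant close to $1$ and only *adds* the logarithm.

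The candidates are not known in advance, so we create them online. Whenever a candidate loses weight, a small part of that weight goes to copies that have moved a server to the current request. Our main lemma shows that these copies make up for all the damage done to the lighter levels by requests that the optimum covers with a heavier server. Placing servers of similar weight on one level then gives both $O(2^k)$ and $O(k\log k)$.

For the lower bound, we find requests whose common solutions form a code with $k^{\Omega(k)}$ words at pairwise distance $\Omega(k)$. We hide one codeword and reveal it through $\Omega(k\log k)$ further requests. Each forces the algorithm to change codewords with constant probability, while the optimum moves only once.

### 1.3 Related Work

For uniform metrics, Fiat and Ricklin (1994) gave a doubly exponential deterministic algorithm for weighted $k$-server. Bansal et al. (2018) extended this to the generalized problem, and gave an $O(k^3\log k)$-competitive randomized algorithm for equal weights. The work closest to our first result is that of Bijoy et al. (2025), which also simulates many lower-level algorithms in parallel. Online balanced partitioning is studied by Avin et al. (2020), and the earlier bound for bisection in Table 1 is due to Bienkowski and Schmid (2024).

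Several of our tools have earlier sources.

- Li et al. (2026) attribute the inspiration for their potential argument to Asi et al. (2023).
- We implement holding a sample with the coupling of Geulen et al. (2010), which needs no threshold test.
- Passing lost weight to other candidates resembles the share updates of Herbster and Warmuth (1998), which Blum and Burch (2000) applied to metrical task systems.
- Additive composition of ratios across levels appears in the unfair task systems of Bartal et al. (1997).
- Blum et al. (2003) use exponential weights over offline strategies.
- Our code is obtained by planting, as in Achlioptas and Coja-Oghlan (2008).

### 1.4 Organization

Section 2 defines the problems. Section 3 presents the algorithm and outlines its analysis. Section 4 proves the lower bound for equal weights. Appendix A treats balanced partitioning, and Appendix B contains the proofs omitted from Sections 3 and 4.

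## 2 Preliminaries

### 2.1 Competitive Analysis

For a request sequence $\sigma$, let $\mathrm{ALG}(\sigma)$ be the cost of an online algorithm. Let $\mathrm{OPT}(\sigma)$ be the minimum cost of an offline solution with the same starting point. A randomized algorithm is *$R$-competitive* if there is a constant $b$ such that
$$\mathbb E[\mathrm{ALG}(\sigma)]\le R\cdot\mathrm{OPT}(\sigma)+b$$
for every fixed $\sigma$. This is the usual oblivious, or non-adaptive, adversary model. Our upper bounds hold with $b=0$, and our lower bound allows any $b$.

### 2.2 Problem Statement

In *generalized $k$-server on weighted uniform metrics*, server $i\in[k]$ occupies a point of a set $M_i$ and pays $w_i$ per move, where $0<w_1\le\dots\le w_k$. Configurations and requests are elements of $M_1\times\dots\times M_k$. Moving from $x$ to $y$ costs
$$d(x,y)=\sum_{i=1}^k w_i\,\mathbb I\big[x[i]\ne y[i]\big].$$
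A configuration $x$ *serves* a request $r$ if $x[i]=r[i]$ for some $i$. We use the same word when $x$ places only some of the servers. Starting from $x_0$, the algorithm sees $r_t$ at round $t$ and must move to a configuration $x_t$ that serves it.

*Weighted $k$-server on a uniform metric* is the special case in which all $M_i$ are equal and every request has the form $(p,\dots,p)$. We cite one result, which is used only to conclude that our $O(2^k)$ bound is optimal.

**Theorem 2.1** (Ayyadevara and Chiplunkar, 2021). *There is an absolute constant $c_0>0$ such that, for every $k$, there are weights and a uniform metric on which every randomized algorithm for weighted $k$-server has competitive ratio at least $c_02^k$.*

## 3 Algorithm for Weighted Uniform Metrics

The algorithm maintains a random *virtual* configuration, which need not serve the current request. When it fails to do so, we cover the request by a round trip of the lightest server. The task is to make both these failures and the virtual moves rare.

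**Groups and rates.** Split $[k]$ into intervals $G_1,\dots,G_m$ by cutting between $i$ and $i+1$ whenever $w_{i+1}>\frac32w_i$. Write $g_a=|G_a|$ and $c=9/10$, and set
$$D_a=\sum_{j\le a}\Big(\frac54\Big)^{a-j}\sum_{i\in G_j}w_i,\qquad \eta_a=\frac{c^{m-a}w_1}{10D_a}.$$
Moving all servers in $G_1\cup\dots\cup G_a$ costs at most $D_a$. Since $D_a\ge w_1$ and $D_a\ge\frac54D_{a-1}$, we have
$$\eta_a\le\frac1{10},\qquad \eta_a\le c\,\eta_{a-1}\ \ (a\ge2),\qquad \sum_{a=1}^m\eta_aD_a\le w_1. \tag{1}$$

**States.** There is a single, empty, level-$0$ state. A level-$a$ state $S$ is a probability distribution on a finite list of *atoms* $(y,S')$. Here $y$ places the servers of $G_a$, and $S'$ is a level-$(a-1)$ state.

A *random trace* of $S$ is obtained by drawing an atom $(y,S')$ from $S$ and then, recursively, a random trace of $S'$. The trace places all servers in $G_1\cup\dots\cup G_a$. Let $u(S,r)$ be the probability that this placement does not serve $r$. Thus $u=1$ at level $0$, and otherwise
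$$u(S,r)=\mathbb E_{(y,S')\sim S}\big[\mathbb I[y\text{ does not serve }r]\cdot u(S',r)\big]. \tag{2}$$

Algorithm 1 updates a state deterministically. Algorithm 2 keeps a trace consistent with these updates and uses it to serve the requests.

**Theorem 3.1.** *For all weights and every request sequence $\sigma$, Algorithm 2 satisfies $\mathbb E[\mathrm{ALG}(\sigma)]\le R\cdot\mathrm{OPT}(\sigma)$, where*

- *$R=O(2^k)$ in general;*
- *$R=34k\ln(100k)$ if all weights are equal.*

> **Algorithm 1: Updating a state**
>
> **Input:** a level-$a$ state $S$ and a request $r$. **Output:** a level-$a$ state $S^+$.
>
> 1. If $a=0$, return $S$.
> 2. For each atom $(y,S')$ of $S$, with probability $\pi$:
>    - If $y$ serves $r$, *keep* $(y,S')$ with mass $\pi$.
>    - Otherwise, let $q=1-\exp(-\eta_au(S',r))$ and compute $S'^+$ recursively. *Keep* $(y,S'^+)$ with mass $\pi(1-q)$. For each $i\in G_a$, *spawn* $(y^i,S')$ with mass $\pi q/(20g_a)$, where $y^i$ is $y$ with server $i$ moved to $r[i]$.
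> 3. Normalize the masses to obtain $S^+$.

Let $K$ be the measure formed by the kept masses before normalization, and write its total as $1-\bar q$. The total mass in step 3 is $1-\frac{19}{20}\bar q\le1$, so $S^+\ge K$ on every atom. Hence $(S^+-K)/\bar q$ is a probability distribution whenever $\bar q>0$.

> **Algorithm 2: Serving the requests**
>
> Let $S_0$ be the level-$m$ state with one atom at each level, placing the servers at $x_0$. Hold its unique trace. Write $X_t$ for the configuration of the trace held after round $t$.
>
> At round $t=1,2,\dots$:
>
> 1. If $X_{t-1}$ serves $r_t$, move to $X_{t-1}$. Otherwise, move to $X_{t-1}$ with server $1$ relocated to $r_t[1]$.
> 2. Compute $S_t=S_{t-1}^+$ for the request $r_t$.
> 3. Advance the trace, starting at level $m$. At level $0$, do nothing. At level $a\ge1$, with state $S$ and current atom $(y,S')$:
>    - **(i)** If $y$ serves $r_t$, leave the rest of the trace unchanged.
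>    - **(ii)** Otherwise, with probability $\exp(-\eta_au(S',r_t))$, replace the atom by $(y,S'^+)$ and advance the trace below it.
>    - **(iii)** With the remaining probability, draw a new atom from $(S^+-K)/\bar q$ and a fresh random trace below it.

We outline the analysis here and give the full proof in Appendix B.1. Write $u_t=u(S_{t-1},r_t)$. For a fixed request sequence, all states and all $u_t$ are deterministic. A redraw at level $a$ has probability at most $\eta_au_t$ and costs at most $D_a$. By (1), the expected cost of the algorithm is then at most $3w_1\sum_tu_t$.

To bound $\sum_tu_t$, we define a quantity $Z(S,o)\in(0,1]$ that measures how much weight $S$ puts near the offline configuration $o$. Each misplaced server of $G_a$ discounts an atom by a factor $\kappa_a$. We show that $\ln Z$ grows in proportion to $u_t$ whenever $o$ serves the request.

The difficult case is a request that $o$ serves with a server of $G_a$. The lower levels cannot know this, and their update may move weight away from $o$. We show that the resulting relative loss is at most $O(N_{a-1})$ times the lost mass $q$, for a parameter $N_{a-1}$. One spawned atom corrects the misplaced server and gains a factor $1/\kappa_a$. Taking $1/\kappa_a\approx g_aN_{a-1}$ therefore offsets the loss.

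This choice leads to $N_a\approx N_{a-1}\kappa_a^{-g_a}$. For groups of size one, $\ln N_a$ doubles at each level, which gives $2^k$. For a single group of size $k$, we have $\ln(1/\kappa_1)=O(\log k)$, which gives $k\log k$.

## 4 Lower Bound for Equal Weights

In this section $M_i=[k]$ and $w_i=1$ for every $i$, so $d$ is Hamming distance. We first restrict the algorithm to a large code. The following lemma is proved in Appendix B.2.

**Lemma 4.1.** *There is an absolute constant $\xi\in(0,1)$ such that the following holds for all sufficiently large $k$. There is a finite list $L$ of requests for which the set $C$ of configurations serving every request in $L$ satisfies $|C|\ge k^{k/2}$. Moreover, distinct elements of $C$ are at distance greater than $\xi k$.*

We hide a codeword and issue random requests that it serves. Each such request reveals only $O(1)$ bits, so the algorithm remains far from the hidden codeword for $\Omega(k\log k)$ rounds. Repeating the earlier requests prevents it from cheaply staying outside the code.

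**Theorem 4.2.** *Every randomized algorithm for generalized $k$-server on $k$-point uniform metrics with equal weights has competitive ratio $\Omega(k\log k)$.*

*Proof.* Let $k$ be large and let $\tau=\lfloor\frac14k\ln k\rfloor$. An *epoch* is generated as follows.

1. Draw $x^*$ uniformly from $C$.
2. Draw $r_1,\dots,r_\tau$ independently and uniformly from the requests served by $x^*$.
3. For $t=0,\dots,\tau$, let *stage* $t$ consist of $k$ passes through the list $(L,r_1,\dots,r_t)$.

An offline solution serves the epoch at cost at most $k$ by moving to $x^*$.

Fix the algorithm's random bits and everything before the epoch. Call stage $t$ *settled* if the algorithm makes no move during one of its passes. In that case, let $y_t$ be its configuration during the first such pass. Then $y_t\in C$, and $y_t$ serves $r_1,\dots,r_t$. In an unsettled stage the algorithm pays at least $k$, and we let $y_t$ be an arbitrary fixed configuration. Either way, $y_t$ is a function of $r_1,\dots,r_t$.

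We first show that $y_t$ is usually far from $x^*$. Every configuration serves the same fraction $\beta=1-(1-1/k)^k\ge e^{-1/2}$ of all requests. Thus the law of $(x^*,r_1,\dots,r_t)$ has density at most $\beta^{-t}\le k^{k/8}$ with respect to the law in which the requests are uniform and independent of $x^*$. A Hamming ball of radius $k/8$ has at most $2^kk^{k/8}$ points. Therefore
$$\Pr[d(x^*,y_t)\le k/8]\le k^{k/8}\cdot\frac{2^kk^{k/8}}{|C|}\le\big(2k^{-1/4}\big)^k\le\frac12.$$

Now fix $x^*$ and $y_t$ at distance greater than $k/8$. A uniform request is not served by $y_t$ with probability $(1-1/k)^k\ge1/4$. Given this, it matches $x^*$ independently with probability $1/(k-1)$ in each coordinate where $x^*$ and $y_t$ differ. So $x^*$ serves it with conditional probability at least $1-e^{-1/8}\ge1/10$.

Hence a uniform request is served by $x^*$ but not by $y_t$ with probability at least $1/40$. Conditioning on being served by $x^*$ only increases this probability. It follows that, for every $t<\tau$,
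$$\Pr[y_t\text{ does not serve }r_{t+1}]\ge\frac1{80}.$$

When this event occurs, the algorithm pays at least $\xi k$ during stages $t$ and $t+1$. Indeed, either one of these stages is unsettled, or $y_t$ and $y_{t+1}$ are distinct elements of $C$. Each stage belongs to at most two such pairs, so the expected cost of the epoch is at least $\tau\xi k/160$.

Concatenate $N$ independent epochs. An $R$-competitive algorithm must satisfy $N\tau\xi k/160\le RNk+b$. Letting $N\to\infty$ gives $R\ge\tau\xi/160=\Omega(k\log k)$. ∎

## 5 Conclusion

On uniform metrics, the randomized competitive ratio is $\Theta(2^k)$ for weighted $k$-server and for generalized $k$-server with arbitrary weights. It is $\Theta(k\log k)$ for generalized $k$-server with equal weights. Both upper bounds come from nested selections with small relative error.

Our arguments leave open whether these ratios can be attained in polynomial time. They also do not extend directly to general metrics, where one server can move on arbitrarily many scales.

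## A Algorithm for Balanced Partitioning

In online balanced partitioning, $n\ge2$ elements are kept in at least two labeled clusters of equal size. A request is a pair of elements, and it costs $1$ if they lie in different clusters. The partition may be changed at cost $1$ per relocated element, provided the clusters remain equal in size. Online bisection is the case of two clusters. Our algorithm changes its partition only after paying for a request. The offline solution may also change it before.

**Theorem A.1.** *There is a randomized $(4n+8)\ln n$-competitive algorithm for online balanced partitioning.*

*Proof.* Maintain a distribution $S$ over balanced partitions, initially concentrated on the starting partition. Given a request, let $u$ be the mass of the partitions that separate the pair.

Each separating partition keeps half of its mass. It also spreads a quarter of its mass uniformly over the partitions obtained from it by one swap between clusters. All other partitions keep their mass. Let $K$ be the kept measure. Divide all masses by their total $1-u/4$ to obtain $S^+$.

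The algorithm holds a sample from $S$. If the sample separates the pair, then with probability $1/2$ it is redrawn from $(S^+-K)/(u/2)$. The resulting sample has law $S^+$, and the expected cost of the round is at most $(1+n/2)u$.

Let $o$ be the offline partition. Let $h(y,o)$ count the elements assigned differently by $y$ and $o$, and put
$$Z=\mathbb E_{y\sim S}\big[n^{-2h(y,o)}\big].$$
Initially $Z=1$, and always $Z\le1$. Each element relocated by the offline solution lowers $\ln Z$ by at most $2\ln n$.

Suppose that $o$ does not separate the requested pair but $y$ does. Then some element is misplaced in $y$. Its target cluster contains another misplaced element, and swapping the two lowers $h$ by at least one. There are at most $n^2/2$ swaps, so this swap receives at least a $1/(2n^2)$ fraction of the mass of $y$. Its contribution to $Z$ replaces the half that $y$ lost. After normalization, $\ln Z$ rises by at least $u/4$.

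If $o$ separates the pair, the offline solution pays $1$, and the kept masses alone show that $\ln Z$ changes by at least $u/4-\ln2$. Summing over rounds gives $\sum u\le8\ln n\cdot\mathrm{OPT}$, which proves the theorem. ∎

## B Omitted Proofs

### B.1 Proof of Theorem 3.1

When the request is clear, we write $u(S)$ for $u(S,r)$. For $0\le x\le1/10$ we have $\frac{19}{20}x\le1-e^{-x}\le x$. By (1) and (2), the quantities in Algorithm 1 therefore satisfy
$$\tfrac{19}{20}\eta_au(S')\le q\le\eta_au(S'),\qquad \tfrac{19}{20}\eta_au(S)\le\bar q\le\eta_au(S). \tag{3}$$

We first bound the cost of the algorithm.

**Lemma B.1.** *For every fixed request sequence, $\mathbb E[\mathrm{ALG}]\le3w_1\sum_tu_t$.*

*Proof.* We prove the following claim by induction on $a$. Advancing a random trace of a level-$a$ state $S$ produces a random trace of $S^+$, with expected virtual movement at most $u(S)\sum_{b\le a}\eta_bD_b$. Level $0$ is immediate.

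Branches (i) and (ii) reach each kept atom with probability equal to its mass in $K$. Branch (iii) has total probability $\bar q$ and contributes the measure $S^+-K$. So the new top atom has law $S^+$.

Given the branch and the new atom, the trace below it is a random trace of that atom's lower state. This is clear for (i) and (iii). For (ii), the coin is independent of the lower trace given the atom, so the induction hypothesis applies.

By (3), branch (iii) contributes at most $\eta_au(S)D_a$ to the expected movement. By induction and (2), branch (ii) contributes at most $u(S)\sum_{b<a}\eta_bD_b$. This proves the claim.

The held trace is thus always a random trace of the current state. So $X_{t-1}$ fails to serve $r_t$ with probability $u_t$, and (1) gives $\mathbb E[d(X_{t-1},X_t)]\le w_1u_t$. By the triangle inequality, the actual cost is at most the virtual movement plus $2w_1$ for each failure. ∎

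We next define the potential. Set $N_0=z_0=1$ and $\eta_0=\eta_1/c$. For $a\in[m]$, let
$$\rho_a=\frac{\eta_a}{c\,\eta_{a-1}},\qquad \kappa_a=\frac1{100g_aN_{a-1}},\qquad N_a=\frac{3N_{a-1}}{\kappa_a^{g_a}},\qquad z_a=\kappa_a^{g_a}z_{a-1}^{\rho_a}.$$
By (1), $0<\rho_a\le1$. Since $z_{a-1}\le1$, we have
$$N_az_a=3N_{a-1}z_{a-1}^{\rho_a}\ge3N_{a-1}z_{a-1}. \tag{4}$$
In particular, $N_az_a\ge1$ for every $a$.

For a configuration $o$ and a placement $y$ of $G_a$, let $h(y,o)$ be the number of $i\in G_a$ with $y[i]\ne o[i]$. Define $Z=1$ at level $0$. For a level-$a$ state with $a\ge1$, define
$$Z(S,o)=\mathbb E_{(y,S')\sim S}\Big[\kappa_a^{h(y,o)}Z(S',o)^{\rho_a}\Big].$$
By induction, $z_a\le Z(S,o)\le1$.

**Lemma B.2.** *Let $S$ be a level-$a$ state, let $S^+$ be its update on a request $r$, and let $o$ be any configuration.*

- **(A)** *We always have $Z(S^+,o)\ge Z(S,o)-\eta_aN_az_a\,u(S)$.*
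- **(B)** *If $o[i]=r[i]$ for some $i\in G_1\cup\dots\cup G_a$, then $Z(S^+,o)\ge e^{c\eta_au(S)}Z(S,o)$.*

*Proof.* We induct on $a$. At level $0$, part (A) is trivial and part (B) is vacuous. Let $a\ge1$.

An atom whose placement serves $r$ makes the same contribution to $Z$ before and after the update, apart from normalization. Consider an atom $(y,S')$ of probability $\pi$ whose placement does not serve $r$. Write
$$u'=u(S'),\qquad V=Z(S',o)^{\rho_a},\qquad V^+=Z(S'^+,o)^{\rho_a},\qquad \zeta=z_{a-1}^{\rho_a}.$$
Both $V$ and $V^+$ lie in $[\zeta,1]$. The atom originally contributes $\pi\kappa_a^{h(y,o)}V$. Before normalization, its kept successor contributes $\pi\kappa_a^{h(y,o)}e^{-\eta_au'}V^+$.

On $[z_{a-1},1]$, the increasing function $x\mapsto x^{\rho_a}$ has derivative at most $\rho_a\zeta/z_{a-1}$. Part (A) at level $a-1$ therefore gives
$$V^+\ge V-\rho_a\eta_{a-1}N_{a-1}\zeta u'=V-\frac{\eta_aN_{a-1}\zeta u'}{c}.$$
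Using $V^+\le1$ and $N_{a-1}\zeta\ge N_{a-1}z_{a-1}\ge1$, we obtain
$$e^{-\eta_au'}V^+\ge V^+-\eta_au'\ge V-3\eta_aN_{a-1}\zeta u'. \tag{5}$$

*Part (A).* Multiply (5) by $\pi\kappa_a^{h(y,o)}$ and sum over atoms, using $\kappa_a\le1$ and (2). The kept atoms lose at most $3\eta_aN_{a-1}\zeta\,u(S)$ in total. By (4), this equals $\eta_aN_az_au(S)$. Spawning and normalization can only increase $Z$, so (A) follows.

*Part (B).* We show that, before normalization, the successors of each atom contribute at least as much as the atom did. There are two cases.

Suppose first that $o[i]=r[i]$ for some $i\in G_a$. Since $y$ does not serve $r$, we have $h(y^i,o)=h(y,o)-1$. The spawned atom $(y^i,S')$ thus contributes $\pi\kappa_a^{h(y,o)}$ times
$$\frac{q}{20g_a\kappa_a}V=5N_{a-1}qV\ge3\eta_aN_{a-1}\zeta u',$$
where we used (3) and $V\ge\zeta$. This covers the loss in (5).

Otherwise, $o$ serves $r$ with a server in a lower group. Part (B) at level $a-1$ gives
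$$V^+\ge e^{\rho_ac\eta_{a-1}u'}V=e^{\eta_au'}V.$$
So the kept successor alone contributes enough.

Finally, by (3), normalization divides by
$$1-\tfrac{19}{20}\bar q\le\exp\!\Big(-\big(\tfrac{19}{20}\big)^2\eta_au(S)\Big)\le e^{-c\eta_au(S)}.$$
This proves (B). ∎

*Proof of Theorem 3.1.* For a level-$m$ state, define
$$\Phi(S,o)=-\frac{\ln Z(S,o)}{c\,\eta_m}\ge0.$$
Then $\Phi(S_0,x_0)=0$.

Suppose that $o$ changes in one coordinate $i\in G_a$. Below level $a$, the values of $Z$ are unaffected. At level $a$, each value of $\ln Z$ changes by at most $\ln(1/\kappa_a)$. Each higher level $b$ multiplies this bound by $\rho_b$. Since $\prod_{b>a}\rho_b=\eta_m/(c^{m-a}\eta_a)$, the potential changes by at most
$$\frac{\ln(1/\kappa_a)}{c^{m-a+1}\eta_a}=\frac{10D_a\ln(1/\kappa_a)}{c^{2(m-a)+1}w_1}.$$
Let $v_a$ be the smallest weight in $G_a$, and put
$$R=34\max_{a\in[m]}\Big(\frac54\Big)^{m-a}\frac{D_a}{v_a}\ln\frac1{\kappa_a}. \tag{6}$$
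Because $30/c\le34$ and $c^{-2}\le5/4$, the change above is at most $Rw_i/(3w_1)$.

Let $o_0=x_0,o_1,o_2,\dots$ be an optimal offline solution. At round $t$, first change $o_{t-1}$ to $o_t$ and then update the state. Since $o_t$ serves $r_t$, Lemma B.2(B) gives
$$\Phi(S_t,o_t)-\Phi(S_{t-1},o_{t-1})\le\frac{R}{3w_1}d(o_{t-1},o_t)-u_t.$$
Summing over $t$ and applying Lemma B.1 yields $\mathbb E[\mathrm{ALG}]\le R\cdot\mathrm{OPT}$. It remains to evaluate (6).

**Equal weights.** Here $m=1$, $D_1/v_1=k$ and $\kappa_1=1/(100k)$. Hence $R=34k\ln(100k)$.

**Arbitrary weights.** Let $k_a=g_1+\dots+g_a$ and $\Lambda_a=2+\ln(100N_a)$. Then $6\le\Lambda_0\le7$, and $\Lambda_a$ is increasing in $a$. The recurrence for $N_a$ gives
$$\Lambda_a=\Lambda_{a-1}+\ln3+g_a(\Lambda_{a-1}-2)+g_a\ln g_a\le F(g_a)\Lambda_{a-1},$$
where $F(g)=g+1+g(g-1)/6$.

For every integer $g\ge1$ we have $gF(g)\le2^{g+1}$. This is checked directly for $g\le4$. Beyond that, $gF(g)$ is a cubic with nonnegative coefficients, so it grows by a factor of at most $(5/4)^3<2$ per step. Together with $F(1)=2$, this also gives $F(g)\le2^g$.

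Fix $a$ and let $g^*=\max\{1,g_1,\dots,g_{a-1}\}$. Apply the first inequality to a largest earlier group, if there is one, and the second to the other earlier groups. This gives $g^*\Lambda_{a-1}\le14\cdot2^{k_{a-1}}$. Consequently,
$$g^*\ln\frac1{\kappa_a}=g^*(\Lambda_{a-1}-2+\ln g_a)\le14g_a2^{k_{a-1}}. \tag{7}$$

Within $G_a$, consecutive weights differ by a factor of at most $3/2$, so their sum is at most $2(3/2)^{g_a}v_a$. For $j<a$, every weight in $G_j$ is at most $(2/3)^{a-j}v_a$. Therefore
$$\frac{D_a}{v_a}\le2\Big(\frac32\Big)^{g_a}+\sum_{j<a}\Big(\frac56\Big)^{a-j}g_j\le7g^*\Big(\frac32\Big)^{g_a}. \tag{8}$$

Finally, $g(3/2)^g\le2^{g+1}$ for all $g\ge1$, and $(5/4)^{m-a}\le2^{k-k_a}$. Substituting (7) and (8) into (6) gives
$$R\le34\cdot7\cdot14\cdot2\cdot2^k=O(2^k).\qquad∎$$

### B.2 Proof of Lemma 4.1

*Proof.* A *family* is a tuple $(\phi_1,\dots,\phi_k)$ of permutations of $[k]$. It defines the $k$ requests
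$$\big(\phi_1^{-1}(v),\dots,\phi_k^{-1}(v)\big),\qquad v\in[k].$$
A configuration $x$ serves all of them exactly when $i\mapsto\phi_i(x[i])$ is a bijection of $[k]$. We let $L$ consist of the requests of $s=\lceil\frac14\ln k\rceil$ families, and we take $\xi=e^{-32}/2$.

If all permutations are independent and uniform, a fixed configuration belongs to $C$ with probability
$$p=(k!/k^k)^s\ge e^{-ks}.$$
We instead use the *planted* distribution. First draw $x^*$ uniformly from $[k]^k$. Then draw the permutations uniformly, conditioned on $x^*\in C$. We show that each of the two required properties fails with probability less than $1/2$.

**Size.** The planted law of the permutations has density $|C|/(k^kp)$ with respect to the uniform law. Hence, for large $k$,
$$\Pr\big[|C|<k^{k/2}\big]\le\frac{k^{k/2}}{k^kp}\le\exp\!\Big(-k\big(\tfrac14\ln k-1\big)\Big)<\frac12.$$

**Distance.** Fix $x^*$. The families are now independent. Suppose that $x,y\in C$ differ exactly on a set $J$ of size $j$, with $1\le j\le\xi k$. In every family, the two bijections agree outside $J$, so
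$$\{\phi_i(x[i]):i\in J\}=\{\phi_i(y[i]):i\in J\}. \tag{9}$$
This condition depends only on $J$ and on the restrictions of $x$ and $y$ to $J$. There are at most $k^{3j}$ choices for these data. Fix one of them.

For each $i\in J$, at least one of $x[i]$ and $y[i]$ differs from $x^*[i]$. By symmetry, assume that $y[i]\ne x^*[i]$ for at least $j/2$ indices of $J$.

In one family, reveal $\phi_i(x^*[i])$ for all $i$, and $\phi_i(x[i])$ for all $i\in J$. The planting condition involves only revealed values. So, for the indices just chosen, the values $\phi_i(y[i])$ are independent, and each is uniform on at least $k-2$ possibilities. For (9) to hold, they must all fall in a revealed set of size at most $j$. This has probability at most
$$\Big(\frac{j}{k-2}\Big)^{j/2}\le(2\xi)^{j/2}=e^{-16j}.$$
Thus (9) holds in all $s$ families with probability at most $e^{-16sj}\le k^{-4j}$. By a union bound, the probability that $C$ contains two distinct points within distance $\xi k$ is at most
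$$\sum_{j\ge1}k^{3j}k^{-4j}=\frac1{k-1}<\frac12.$$

Some choice of the families therefore has both properties. ∎
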